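# The shock ahead of an expanding piston of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** A solid body grows from a point, at a constant rate, into a gas at rest in three dimensions. For a sphere the resulting shock was computed by Taylor, and Lighthill predicted that it is exponentially weak when the sphere is slow. Existence has been known only for spheres and their small perturbations.

We remove this restriction for polytropic potential flow. A sufficiently slow piston of any smooth shape and any topology drives exactly one pseudo-subsonic self-similar flow with a single smooth shock. We determine the strength of that shock in each direction. Its logarithm depends, to leading order, only on the volume of the piston, but the strength itself generally varies by an exponentially large factor along the shock.

For star-shaped pistons we also obtain a large-data result: the solution continues smoothly in the piston speed, without folds, until the flow becomes pseudo-sonic at the boundary.

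## 1 Introduction

### 1.1 Background

Let a gas be at rest in $\mathbb R^3$, and let a piston occupy the set $tP$ at time $t>0$. The displaced gas is expected to be enclosed by a shock $tS$. This is a basic model for the generation of shocks in several dimensions.

If $P$ is a ball about the origin, the problem reduces to an ordinary differential equation, which Taylor [12] integrated numerically. At small piston Mach number $M$, acoustics predicts a front without any jump. Lighthill [11] showed formally that there is a shock nevertheless, whose strength is roughly $\exp(-1/((\gamma+1)M^3))$.

For other shapes one has a free boundary problem in three independent variables. Slow pistons are a singular limit of this problem: the shock is invisible at every order of the acoustic expansion, and it lies exponentially close to the sphere on which the equation changes type.

### 1.2 Main result

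We use potential flow with pressure $\rho^\gamma/\gamma$, in units where the undisturbed density and sound speed are $1$. A *piston* is a nonempty bounded open set with smooth boundary and connected exterior. A *regular flow* is a self-similar flow with one smooth compressive shock, which is smooth and pseudo-subsonic between piston and shock (Definition 2.2).

For a piston $K$ with outer normal $\nu$, let $U$ be the decaying harmonic function outside $K$ with $\partial_\nu U=-\xi\cdot\nu$ on $\partial K$. It has an expansion
$$U(\xi)=\frac{\alpha}{|\xi|}+\frac{m\cdot\xi}{|\xi|^3}+O(|\xi|^{-3}),\qquad \alpha=\frac{3|K|}{4\pi},\quad m\in\mathbb R^3 .$$

**Theorem 1.** *Let $\gamma\ge1$ and let $K$ be any piston. For all sufficiently small $\epsilon>0$, the piston $\epsilon K$ drives exactly one regular flow. Its shock is strictly convex. The velocity at $x=X/t$ is $-\epsilon\nabla U(x/\epsilon)+O(\epsilon^3)$. The density $\rho_S(\omega)$ behind the shock in the direction $\omega$ satisfies*
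$$(\gamma+1)\log\frac1{\rho_S(\omega)-1}=\frac1{\alpha\epsilon^3}-\frac{3\,m\cdot\omega}{\alpha^2\epsilon^2}+O(\epsilon^{-3/2}),\tag{1.1}$$
*uniformly in $\omega\in S^2$.*

**Theorem 2.** *Let $1\le\gamma\le5$ and let $\partial K$ be a smooth radial graph. There is an $\epsilon_*\in(0,\infty]$ such that the flows of Theorem 1 extend to a smooth family of regular flows, driven by $\epsilon K$ for $0<\epsilon<\epsilon_*$. Each of them is locally unique. If $\epsilon_*<\infty$, then the maximum of the pseudo-Mach number over piston and shock tends to $1$ as $\epsilon\uparrow\epsilon_*$.*

**Remark 1.1.** Near the shock these flows are not small relative perturbations of Taylor's. If $K$ is the unit ball with center $\xi_0$, then $\alpha=1$ and $m=\frac32\xi_0$. The largest and smallest strength then have the ratio $\exp\big((9|\xi_0|+o(1))/((\gamma+1)\epsilon^2)\big)$.

**Remark 1.2.** Theorem 2 has the form of the critical Mach number theorems for subsonic flow past a profile [1]. The family cannot end through a fold, a vacuum, or a shock that vanishes, breaks or touches the piston, unless ellipticity is lost as well. We do not decide for which shapes $\epsilon_*$ is finite, and we prove global uniqueness only for small $\epsilon$.

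### 1.3 Related work

S. Chen [4] proves existence of the symmetric self-similar potential flow and of its small perturbations. Li, Witt and Yin [10] construct global shocks for small time-dependent perturbations of a uniformly expanding sphere. Spherical pistons for the Euler equations are studied in [2, 14].

Large-data self-similar shocks in two variables are constructed by Elling and Liu [6] for flow onto a wedge, and by Chen and Feldman [3] for regular reflection. We use the ellipticity principle of [5] and a parabolic rescaling at the sonic boundary as in [3]. As in [6], we deform solutions inside a set defined by inequalities and show that each inequality is strict.

Formula (1.1) is what Whitham's formal method of nonlinear corrections along rays [13] leads one to expect. The radiation field enters it much as it enters the lifespan of small solutions of quasilinear wave equations [8, 9]. Comparison of a free boundary with its dilates is a classical device of Lavrentiev.

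### 1.4 Overview

Section 2 introduces the equations and the spherical flows. Section 3 collects maximum principles that hold at every piston speed. Section 4 proves both theorems; its plan is explained in Section 4.2. A regularity estimate is deferred to the Appendix.

### 1.5 Notation

We write
$$k=\gamma+1,\qquad r=|x|,\qquad\omega=x/r,\qquad y=1-r,\qquad u=1-r^2 .$$
The Hessian is $\nabla^2$, and $\nabla_\omega$ is the covariant derivative on $S^2$. The piston normal $\nu$ points into the gas, and the shock normal $n$ points upstream. Constants $C$ may depend on $K$ and $\gamma$. The relation $a\asymp b$ means $C^{-1}b\le a\le Cb$.

## 2 Potential flow

### 2.1 Self-similar potential flow

Let $h=\int_1^\rho t^{\gamma-2}dt$ be the enthalpy and $c^2=1+(\gamma-1)h$ the squared sound speed. The equations are
$$\rho_t+\operatorname{div}(\rho\nabla\phi)=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+h=0 .$$
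We take $\phi(t,X)=-t\,w(X/t)$, so that the velocity is $-\nabla w$. Set
$$\Psi=w+\tfrac12r^2,\qquad z=\nabla\Psi=x+\nabla w .$$
Then $h=\Psi-\frac12|z|^2$ and $\operatorname{div}(\rho z)=3\rho$. Equivalently,
$$\mathcal N[w]:=A[w]:\nabla^2w=0,\qquad A[w]=c^2I-z\otimes z .\tag{2.1}$$
On the piston surface $\Gamma$ we impose the slip condition
$$z\cdot\nu=0 .\tag{2.2}$$
Equation (2.1) is elliptic where the *pseudo-Mach number* $L=|z|/c$ is less than $1$. With $T:=1+(\gamma-1)\Psi=c^2+\frac{\gamma-1}2|z|^2$, this means
$$|z|^2<2T/k,\qquad\text{and then}\qquad 2T/k\le c^2 .\tag{2.3}$$

### 2.2 Shock conditions

Upstream $w=0$. The shock speed is $\sigma=x\cdot n$; put $x_T=x-\sigma n$. Continuity of $w$ and conservation of mass give $z=x_T+(\sigma/\rho)n$ downstream. Hence
$$\sigma^2=\frac{2h}{1-\rho^{-2}}=\frac{\int_1^\rho t^{k}\,t^{-3}dt}{\int_1^\rho t^{-3}dt}.$$
This weighted mean shows that $\sigma$ increases smoothly from $1$ to $\infty$ with $\rho$. It also shows that $\sigma=1+\frac k4(\rho-1)+O((\rho-1)^2)$, and that $\sigma/\rho<c$ for $\rho>1$. A compressive shock is therefore described by
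$$w=0,\qquad \sigma>1,\qquad \nabla w=-G(\sigma)n,\tag{2.4}$$
where $G(\sigma)=\sigma(1-1/\rho)$ is smooth and strictly increasing, with $G(1)=0$ and $G'(1)=4/k$.

Prandtl's relation for the full Euler equations becomes an inequality here.

**Lemma 2.1.** *At a compressive shock, $k\sigma^2/\rho\le2+(\gamma-1)\sigma^2$.*

*Proof.* After substituting $\sigma^2$, the claim is $\rho^\gamma-\rho^{-1}-kh\ge0$. The left side vanishes at $\rho=1$. Its derivative is $\rho^{-2}(\gamma\rho^{\gamma+1}+1-k\rho^\gamma)$, which is nonnegative by the inequality of the means. ∎

**Definition 2.2.** A *regular flow* driven by a piston $P$ consists of a smooth surface $S=\{r=s(\omega)\}$ enclosing $\overline P$ and a function $w\in C^\infty(\overline\Omega)$, where $\Omega=\{r<s(\omega)\}\setminus\overline P$. We require $\rho>0$ and $L<1$ on $\overline\Omega$, (2.1) in $\Omega$, (2.2) on $\Gamma=\partial P$, and (2.4) on $S$.

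### 2.3 Linearization

A variation $f$ of $w$ displaces the shock by $f/G$ in the direction $n$. The linearization of (2.1) is
$$\mathcal Lf=A:\nabla^2f+(\gamma-1)\Delta w\,(f-z\cdot\nabla f)-2\nabla^2w(z,\nabla f).$$
The linearization of $|\nabla w|-G(-x\cdot\nabla w/|\nabla w|)$ on the moving shock has the form
$$\mathcal Sf=\Big(-n+\frac{G'}{G}x_T\Big)\cdot\nabla f+a_0f .\tag{2.5}$$
We will not need the coefficient $a_0$. A solution is *nondegenerate* if
$$\mathcal Lf=0\ \text{ in }\Omega,\qquad\partial_\nu f=0\ \text{ on }\Gamma,\qquad\mathcal Sf=0\ \text{ on }S\tag{2.6}$$
implies $f=0$.

To perturb a solution, pull the problem back to a fixed domain by a radial stretching and take $(w,s)\in C^{2,1/2}\times C^{2,1/2}$ as the unknown. Eliminating the variation of $s$ leaves the oblique derivative problem (2.6), which has Fredholm index zero. So the implicit function theorem applies at every nondegenerate solution. The solutions it produces are smooth, by Schauder theory after the hodograph transform that takes $w$ as a coordinate near $S$.

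### 2.4 Spherical pistons

For radial flows put $v=-w_r$. Then
$$\frac{dv}{dr}=-\frac{2v}{r(1-L^2)},\qquad\frac{dh}{dv}=r-v,\qquad L=\frac{r-v}c .\tag{2.7}$$
Start from a shock at $r=\sigma>1$, with downstream density $\rho_\sigma$, and move inward. While $r>v$, the quantities $v$, $vr^2$ and $h$ increase, and $r-v$ and $L$ decrease. So $r-v$ has a first zero at some radius $b(\sigma)>0$, and this zero is simple. We obtain a regular flow $w_\sigma$ driven by the ball of radius $b(\sigma)$, depending continuously on $\sigma$. We extend $w_\sigma$ to $r<b$, as a $C^1$ function, by keeping $\Psi$ constant.

Conservation of mass reads $\sigma^3=3\int_b^\sigma\rho r^2dr$, and $0\le\Psi_r\le\sigma/\rho_\sigma$. Thus
$$b^3\ge\sigma^3(1-\rho_\sigma^{-1}),\qquad\Psi\ge\sigma^2(\tfrac12-\rho_\sigma^{-1}).\tag{2.8}$$

**Lemma 2.3.** *Define $\delta$ by $G(\sigma)=e^{-1/(k\delta)}$. For small $\delta$, for $r\ge\frac1{10}$ and $y\ge\delta^6$,*
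$$\Big|\partial_r^j\Big(w_\sigma-\frac{\delta y^2}r\Big)\Big|\le C\delta^2|\log\delta|\,y^{2-j}\qquad(j=0,1,2,3).$$
*Moreover $b^3\asymp\delta$, and $w_\sigma\le C\delta y^2/(r+\delta^{1/3})$ for $y\ge\delta^6$.*

*Proof.* Let $Y=r^{-2}-1$ and $Q=Y/v$. By (2.7),
$$\frac{dQ}{dv}=\frac E{v^2},\qquad E=1-\frac{(1-v/r)^2}{c^2}\ge0 .$$
At the shock $Q=-k/2+o(1)$. For $r\ge\frac1{10}$ we have $h=v+O(v^2+v|Y|)$, hence $E=kv+O(v^2+v|Y|)$ and
$$dQ/dv=k/v+O(1+|Q|).$$
Since $Q$ is increasing, $\int|Q|\,dv\le|Y|+C\le C$. Therefore
$$Y/v=\delta^{-1}+k\log v+O(1).$$
For $y\ge\delta^{10}$ this gives $v\ge\delta^{11}/C$, and then $v=\delta Y(1+O(\delta|\log\delta|))$. We integrate to estimate $w_\sigma$; the range $y\le\delta^{10}$ contributes $O(\delta^{21})$. Higher derivatives follow from (2.7).

For $b\le r\le\frac12$ we have $L\le r$, so $(\log vr^2)_r=O(r)$ and $vr^2\asymp\delta$. This yields the remaining claims. ∎

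## 3 Maximum principles

### 3.1 Pseudo-Mach number in the interior

The following is a form of the ellipticity principle of [5].

**Proposition 3.1.** *In a regular flow, $L$ attains its maximum on $\Gamma\cup S$.*

*Proof.* Suppose $L$ has an interior maximum $L_0>0$. Then $\lambda\Psi-h$ has a maximum at the same point, where $\lambda=2/(2+(\gamma-1)L_0^2)$. Put $W=\nabla^2w$ and $a=A/c^2$.

Since $\nabla h=-Wz$, we have $Wz=-\lambda z$ at that point. So $L$ and $z/|z|$ are both stationary along $z$, that is, $z\cdot\nabla a=0$. Differentiating $a:W=0$ gives $a:(z\cdot\nabla W)=0$. Hence
$$a:\nabla^2(\lambda\Psi-h)=\lambda\operatorname{tr}a+a:W^2>0,$$
which is impossible at a maximum. ∎

### 3.2 Comparison with spherical flows

**Proposition 3.2.** *Let $w$ be a regular flow.*

1. *If $\Gamma\subset\{r<b(\sigma)\}$ for all $\sigma\ge\sigma_0$, then $S\subset\{r<\sigma_0\}$ and $w<w_{\sigma_0}$.*
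2. *If $\Gamma$ is a radial graph, then $w>0$ in $\Omega\cup\Gamma$. If in addition $\Gamma\subset\{r>b(\sigma)\}$ for all $\sigma\le\sigma_1$, then $S\subset\{r>\sigma_1\}$.*

*Proof.* Where $r>b$, the difference $w-w_\sigma$ solves a homogeneous linear elliptic equation. If the two shocks touch, then (2.4) gives equal gradients at the point of contact. So if the flows are ordered and touch in the interior or at the shock, the strong maximum principle and the Hopf lemma make them agree nearby. The agreement spreads inward along the ray until $\Gamma$ or $r=b$ is reached.

1\. By (2.8) the conclusion holds for large $\sigma$. Decrease $\sigma$ until a first contact occurs. We may then assume that the contact point has $r\le b$. There $z=0$; on $\Gamma$ this uses (2.2). Since $\Psi$ is maximal over $\overline\Omega\cap\{r\le b\}$ at this point, $\nabla^2\Psi\le0$. But (2.1) with $z=0$ gives $\Delta\Psi=3$.

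2\. On $\Gamma$ we have $\partial_\nu w=-x\cdot\nu<0$, so $w$ has no minimum there, and $w>0$ follows. By Lemma 2.3, for $\sigma$ near $1$ we have $S\subset\{r>\sigma\}$ and $w>w_\sigma$ on $\overline\Omega\cap\{r\le\sigma\}$. Increase $\sigma$. A first contact yields a contact point on $\Gamma$. There $\partial_\nu(w-w_\sigma)=-(r-v)\,x\cdot\nu/r<0$, a contradiction. ∎

### 3.3 The linearized problem

**Lemma 3.3.** *Let $D=\Omega$ or $D=\Omega\cap\{r>\frac12\}$, and assume $A>0$. Suppose $B^\sharp>0$ on $\overline D$, $\mathcal LB^\sharp<0$ in $D$ and $\mathcal SB^\sharp<0$ on $S$. If $\mathcal Lf=0$ and $\mathcal Sf=0$, then $|f|/B^\sharp$ attains its maximum on $\partial D\setminus S$. If $D=\Omega$ and $\partial_\nu B^\sharp<0$ on $\Gamma$, then the solution is nondegenerate.*

*Proof.* Let $\lambda>0$ be the maximum. For one choice of sign, $g=\lambda B^\sharp\pm f\ge0$ has a zero. At an interior zero $\mathcal Lg\ge0$, at a zero on $S$ we have $\mathcal Sg\ge0$, and at a zero on $\Gamma$ we have $\partial_\nu g\ge0$. Each contradicts the corresponding hypothesis. ∎

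For large data we use the adjoint problem instead.

**Proposition 3.4.** *For $1\le\gamma\le5$, every regular flow is nondegenerate.*

*Proof.* Let $f$ solve (2.6). The variations of $\rho$ and $\rho z$ are
$$\dot\rho[f]=\rho c^{-2}(f-z\cdot\nabla f),\qquad J[f]=\rho c^{-2}(A\nabla f+fz).$$
They satisfy $\operatorname{div}J=3\dot\rho$, with $J\cdot\nu=0$ on $\Gamma$. The field $F=\rho z-x$ has divergence $3(\rho-1)$ and equals $(\rho-1)x_T$ on $S$. Linearizing $F\cdot n=0$ on the moving shock gives
$$J\cdot n=\operatorname{div}_S(fF/G)-3(\rho-1)f/G .$$

As in Kato's inequality, test the equation with $M\min(f_+/\tau,1)$, where $M>0$ is smooth. When the derivative falls on the second factor, we get one term of favorable sign. The others are bounded by integrals of $C|\nabla f|$ over $\{0<f<\tau\}$, in $\Omega$ or in $S$. Letting $\tau\downarrow0$,
$$\int_\Omega\big(J[f_+]\cdot\nabla M+3M\dot\rho[f_+]\big)+\int_S\frac{f_+}G\big(F\cdot\nabla M+3(\rho-1)M\big)\le0 .$$

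Choose $M=T^{-3/2}$. The first integrand becomes $3\rho T^{-5/2}(f_+-\frac k2z\cdot\nabla f_+)$. The second becomes $3T^{-5/2}f_+\frac\rho\sigma(1+\frac{\gamma-1}2\sigma^2)$. Integrate by parts, using $\operatorname{div}(\rho z)=3\rho$ and $\rho z\cdot n=\sigma$:
$$\int_\Omega\frac{\rho f_+}{T^{5/2}}\Big[1+\frac{3k}2-\frac{5k(\gamma-1)|z|^2}{4T}\Big]+\int_S\frac{\rho f_+}{2\sigma T^{5/2}}\Big[2+(\gamma-1)\sigma^2-\frac{k\sigma^2}\rho\Big]\le0 .$$
By (2.3) the first bracket is at least $5-\gamma$, with strict inequality if $\gamma>1$. The second is nonnegative by Lemma 2.1. So $f_+=0$. The same argument applies to $-f$. ∎

## 4 Construction of the flow

### 4.1 Problems

The main task is to keep $L<1$ near the shock, where $1-L$ is exponentially small. In two variables there is a pointwise extremum principle for $L$ at the shock [6]. Its proof does not carry over, because the transverse curvature of the shock is an additional unknown.

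Comparison with spherical flows is not enough either. Ellipticity requires the slope of the shock to be at most of the order of the square root of its *local* strength. By Remark 1.1, that strength has no single scale.

### 4.2 Approach

We deform a spherical flow into the desired one, within a set of functions that are nearly acoustic for $y\ge\epsilon^2$ and nearly one-dimensional for $y\le\epsilon^2$.

In the latter region, with $v=-w_r$, the function $(rv)^q$ is a strict supersolution of the linearized problem for $1<q<2$. Angular derivatives of $w$ solve the linearized problem, so they decay like $v^q$. For $q>\frac32$ this is better than ellipticity requires. The equation then reduces to an ordinary differential equation along each ray, whose solution gives (1.1).

### 4.3 Function set

In Sections 4.3 to 4.8, $\epsilon$ is small, and $o(1)$ denotes a quantity that tends to zero uniformly as $\epsilon\downarrow0$. Set
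$$q=\tfrac{15}8,\qquad\delta=\alpha\epsilon^3,\qquad\eta=\epsilon^{1/8},\qquad\ell=(r^2+\epsilon^2)^{1/2},\qquad A_0=I-x\otimes x .$$
Fix $R_0$ with $\overline K\subset\{r<R_0\}$. Fix a smooth cutoff $\zeta(r)\ge0$ equal to $1$ for $r\le\frac18$ and to $0$ for $r\ge\frac14$. Define
$$w_{\rm ac}=\delta\frac{y^2}r+\epsilon^4(m\cdot x)\frac{y^2(1+2r)}{r^3},$$
$$w_{\rm in}=\epsilon^2U(x/\epsilon)+\delta(\ell-2)+\epsilon^4(m\cdot x)(2-3/\ell),$$
$$w_c=\zeta w_{\rm in}+(1-\zeta)w_{\rm ac}.$$
Direct calculation gives $A_0:\nabla^2w_{\rm ac}=0$, and $|\nabla^j(w_{\rm in}-w_{\rm ac})|\le C_j\epsilon^5r^{-3-j}$ for $R_0\epsilon\le r\le1$. Hence $A_0:\nabla^2w_c$ is $O(\epsilon^5\ell^{-3})$ and vanishes for $r\ge\frac14$. On $\Gamma=\partial(\epsilon K)$,
$$R_\Gamma:=(x+\nabla w_c)\cdot\nu=O(\epsilon^3).$$

Let $w_\sigma$ be the spherical flow that corresponds to $\delta$ in Lemma 2.3. Put
$$w^0=\zeta w_{\rm in}+(1-\zeta)w_\sigma,\qquad R=\mathcal N[w^0].$$
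Then $R=O(\epsilon^5\ell^{-3}+\epsilon^4)$, and $R=0$ for $r\ge\frac14$. In these error bounds a derivative costs at most a factor $C/\ell$. For $\theta\in[0,1]$ we consider the problem
$$\mathcal N[w]=(1-\theta)R\ \text{ in }\Omega,\qquad z\cdot\nu=(1-\theta)R_\Gamma\ \text{ on }\Gamma,\qquad(2.4)\ \text{ on }S.\tag{$P_\theta$}$$

We call $\overline\Omega\cap\{y\le\epsilon^2\}$ the *layer*, and we write
$$v=w_y=-w_r,\qquad d=2y+kv,\qquad Z=d/v .$$

**Definition 4.1.** A smooth solution of $(P_\theta)$ is *controlled* if
$$|\nabla^j(w-w_c)|\le\eta\delta\ell^{-1-j}\qquad(j\le2,\ \ r\le\tfrac34),\tag{4.1}$$
$$|\partial_y^i\nabla_\omega^j(w-w_c)|\le\eta\delta y^{2-i-j/2}\qquad(i+j\le2,\ \ \epsilon^2\le y\le\tfrac12),\tag{4.2}$$
and if in the layer
$$v>0,\qquad Z\ge k/3,\qquad|d\,v_y-2v|\le\eta v,\tag{4.3}$$
$$d^{-1/2}|\nabla_\omega w|+d^{1/2}|\nabla_\omega v|+|\nabla_\omega^2w|\le\eta v .\tag{4.4}$$

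The function $w^0$ is a controlled solution of $(P_0)$. Indeed, (4.1) and (4.2) follow from Lemma 2.3, and (4.4) is trivial. The monotonicity of $Q$ in that lemma gives $Z\ge k/2-o(1)$. Finally (2.7) gives $d\,v_y=2v(1+O(d))$.

### 4.4 Structure and regularity

Let $w$ be controlled. In the layer, (4.3) gives $v_y>0$ and $2\le d_y\le C$. Hence
$$|y|\le d\le C\epsilon^2,\qquad v\le Cd,\qquad0\le w\le vd .$$
In a frame with radial direction $r$ and tangential directions $\tau$, it follows that
$$A_{rr}=d(1+O(d)),\quad A_{r\tau}=O(\eta v\sqrt d),\quad A_{\tau\tau}=I+O(v),\quad\nabla^2w=v_y\big(\omega\otimes\omega+o(1)\big).\tag{4.5}$$

Write $d\,v_y=2v(1+e)$, so that $|e|\le\eta$. Along each ray,
$$\frac{\partial Z}{\partial\log v}=\frac2{v_y}-\frac{2y}v=k+O(|e|Z).\tag{4.6}$$

**Lemma 4.2.** *On $S$ we have $Z=k/2+o(1)$, and in the layer $Z\ge k/2-o(1)$. For $\epsilon^{40}\le y\le\epsilon^2$,*
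$$v=(2+o(1))\delta y,\qquad w=(1+o(1))\delta y^2.\tag{4.7}$$

*Proof.* On $S$, (4.4) gives $|\nabla w|=v(1+O(\eta^2d))$ and $\sigma=r+O(\eta^2d)$. Then (2.4) gives $-y=(k/4+o(1))v+O(\eta^2d)$, which is the first claim. The second follows because (4.6) is positive when $Z\le k$.

At $y=\epsilon^2$, (4.2) gives $Z=(1+o(1))/\delta$. Since $\eta\log\epsilon\to0$, (4.6) preserves this relation while $v$ decreases by any fixed power of $\epsilon$. In particular the shock is not reached in that range. Now use $2y=(Z-k)v$ and integrate. ∎

If $|\nabla w|,|\nabla w'|\le C\ell$, then
$$|A[w]-A[w']|\le C\big(|w-w'|+\ell|\nabla(w-w')|\big).\tag{4.8}$$
Thus on the whole region $y\ge\epsilon^{40}$,
$$|w|\le\frac{C\delta y^2}\ell,\qquad|\nabla w|\le\frac{C\delta y}{\ell^2},\qquad|\nabla^2w|\le\frac{C\delta}{\ell^3},\qquad|A[w]-A_0|\le\frac{C\delta y}\ell\le C\epsilon^2y.\tag{4.9}$$
By (4.5) and (4.9), a controlled solution has $\rho>0$ and $L<1$.

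**Rescaled boxes.** Take a point with $r\ge\frac12$, and mark the values there by a subscript $0$. Introduce coordinates $\hat x=(\hat x',\hat x_3)$ and a function $\hat w$ by
$$y=y_0+d_0\hat x_3,\qquad\omega=\exp_{\omega_0}(\sqrt{d_0}\,\hat x'),\qquad w=v_0d_0\hat w .$$
By (4.1)–(4.4), $\log v$ and $\log d$ have bounded $\hat x$-gradients as long as $d\asymp d_0$, and the level sets of $w$ have small slope. So on the part of $\overline\Omega$ in a box $|\hat x|\le1/C$ we have $v\asymp v_0$ and $d\asymp d_0$. There $\hat w$ is bounded in $C^2$, with $\partial_3\hat w\asymp1$.

Divide (2.1) by $v_0$. The result is a uniformly elliptic equation for $\hat w$. Its coefficients are smooth in $\hat x,\hat w,\nabla\hat w$ and in the bounded parameters $\sqrt{d_0}$, $y_0/d_0$, $v_0/d_0$.

If the box meets $S$, then $d_0\asymp v_0$. In that case $(\sigma-1)/d_0$ is a smooth function of the same variables, because $\sigma=rv/|\nabla w|$. Hence $(|\nabla w|-G(\sigma))/v_0=0$ is a uniformly smooth and uniformly oblique boundary condition.

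The hodograph transform and Schauder theory now bound $\hat w$ and the shock in every $C^j$ on a smaller box, independently of $\epsilon$. Consequently the rescaled operators $\mathcal L,\mathcal S$ obey uniform Schauder estimates. For $r\le\frac12$ we use boxes of size $\ell/C$.

### 4.5 Barriers

Let $H$ be the decaying harmonic function outside $K$ with $H=1$ on $\partial K$. The Hopf lemma gives $\partial_\nu H<0$. Put $\mu=\ell^{-23/8}y^{7/8}$.

**Lemma 4.3.** *For suitable constants $C_0,C_1$, the function*
$$B=\zeta\cdot\big(\ell^{-7/8}+C_0\epsilon^{-7/8}H(x/\epsilon)\big)+C_1u^q$$
*satisfies, outside the piston and for $r<1$,*
$$B\asymp\ell^{-7/8}y^q,\qquad|\nabla B|\le C\ell\mu,\qquad|\nabla^2B|\le C\mu/y,\qquad A_0:\nabla^2B\le-\mu/C .$$
*On $\Gamma$ it satisfies $\partial_\nu B\le-\epsilon^{-15/8}/C$.*

*Proof.* Choose $C_0$ so that the boundary inequality holds. Since $\Delta\ell^{-7/8}\le-\frac7{64}\ell^{-23/8}$, the term containing $\zeta$ satisfies the differential inequality in a small fixed ball. Outside that ball its second derivatives are bounded. Now choose $C_1$ large, using
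$$A_0:\nabla^2u^q=qu^{q-1}\big((4q-2)r^2-6\big)\le-\tfrac q2u^{q-1}.$$
The other bounds are immediate. ∎

**Lemma 4.4.** *Let $w$ be controlled, and let $w^\lambda(x)=w(x/\lambda)$ with $|\lambda-1|\le\epsilon^2$. At points $x$ of the layer,*
$$\mathcal N[w^\lambda](\lambda x)=(\lambda^{-2}-1)(1+o(1))\,v_y .$$

*Proof.* With $\kappa=\lambda^{-2}$, the left side equals
$$\kappa c_\kappa^2\Delta w-\nabla^2w(x+\kappa\nabla w,\,x+\kappa\nabla w),\qquad c_\kappa^2=1+(\gamma-1)\big(w-x\cdot\nabla w-\tfrac\kappa2|\nabla w|^2\big).$$
This vanishes at $\kappa=1$. By (4.5), its $\kappa$-derivative is $(1+o(1))v_y$. ∎

**Proposition 4.5.** *For every controlled solution there is a function $B^\sharp$ that satisfies all hypotheses of Lemma 3.3. It equals $B$ for $y\ge\epsilon^2$, and $B^\sharp\asymp(v/\delta)^q$ in the layer. In particular, controlled solutions are nondegenerate.*

*Proof.* By (4.9) and Lemma 4.3, $\mathcal LB\le-\mu/C$ for $y\ge\epsilon^{40}$.

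In the layer let $V=rv=\partial_\lambda w^\lambda|_{\lambda=1}$. Lemma 4.4 gives $\mathcal LV=-(2+o(1))v_y$. By (4.3)–(4.5), $A(\nabla V,\nabla V)=(2+o(1))Vv_y$. Therefore
$$\begin{aligned}\mathcal LV^q&=qV^{q-1}\mathcal LV+q(q-1)V^{q-2}A(\nabla V,\nabla V)-(q-1)(\gamma-1)V^q\Delta w\\&=2qV^{q-1}v_y\,(q-2+o(1))<0 .\end{aligned}$$

On its own shock, $w^\lambda$ violates the shock condition by $G(\sigma)/\lambda-G(\lambda\sigma)$. Hence $\mathcal SV=-G-\sigma G'=-4/k+o(1)$. By (4.4), $x_T$ has size $O(\eta\sqrt d)$ and radial component $O(\eta^2d)$. So the first-order part of (2.5), applied to $V$, equals $v_y+o(1)=4/k+o(1)$. Thus
$$\mathcal SV^q=\frac4kV^{q-1}(q-2+o(1))<0 .$$

For $\frac12\epsilon^2\le y\le\epsilon^2$, (4.7) gives $C_1(V/\delta)^q=(1+o(1))B$. By interpolation this also holds in $C^2$ on the rescaled boxes. Join the two functions with a cutoff in $y/\epsilon^2$. This changes $\mathcal LB$ by only $o(\mu)$. ∎

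### 4.6 Strictness of the inequalities

**Proposition 4.6.** *A controlled solution satisfies (4.1)–(4.4) strictly, and $\log(1/v)\le C/\delta$ on $S$. For $\theta=1$ it satisfies the estimates of Theorem 1.*

*Proof.* **Acoustic region.** Let $\tau=\epsilon^{39/8}+(1-\theta)\epsilon^4$. By Section 4.3 and (4.9),
$$|A[w]:\nabla^2(w-w_c)|\le C\tau\mu\quad\text{for }y\ge\epsilon^{15},\qquad|\partial_\nu(w-w_c)|\le C\tau\epsilon^{-15/8}\quad\text{on }\Gamma .$$
On $y=\epsilon^{15}$ we have $|w-w_c|\le C\delta y^2\le C\tau B$. Since $A[w]:\nabla^2B\le-\mu/C$, the maximum principle gives
$$|w-w_c|\le C\tau B\qquad(y\ge\epsilon^{15}).\tag{4.10}$$
Schauder estimates in the rescaled boxes give the corresponding bounds for two derivatives. For $y\ge\epsilon^2$ we have $\tau B\le C\epsilon^{3/4}\delta y^2/\ell$. So (4.1) and (4.2) hold with $C\epsilon^{3/4}$ in place of $\eta$.

**Angular derivatives.** For a unit vector $a$ let $f=(a\times x)\cdot\nabla w$. Rotation invariance gives $\mathcal Lf=0$ for $r\ge\frac12$ and $\mathcal Sf=0$ on $S$. By the previous step, $|f|\le C\epsilon^4$ on $r=\frac12$. Lemma 3.3 and Proposition 4.5 yield
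$$|f|\le C\epsilon^4(v/\delta)^{15/8}\qquad(y\le2\epsilon^2).$$
Apply the rescaled Schauder estimates to $f$. The left side of (4.4) is then at most
$$C\epsilon^4(v/\delta)^{15/8}d^{-1/2}\le C\vartheta Z^{-1/2}v,\qquad\vartheta:=\epsilon^{1/4}(v/\epsilon^5)^{3/8}.$$
In the layer $v\le C\epsilon^5$, so $\vartheta\le C\epsilon^{1/4}$ and (4.4) is strict.

By (4.5), the equation reads $d\,v_y=2v+O(vd+|\nabla^2_\omega w|)$. Hence
$$|e|\le C(\vartheta Z^{-1/2}+d)\le C\epsilon^{1/4}.$$
Together with Lemma 4.2, this makes (4.3) strict.

**Shock strength.** Now (4.6) becomes
$$\frac{\partial Z}{\partial\log v}=k+O(\vartheta\sqrt Z+d\,Z).$$
Along a ray, the integrals of $\vartheta$ and of $d$ with respect to $\log v$ are $O(\epsilon^{1/4})$ and $O(\epsilon^2)$. Integrate from $y=\epsilon^2$ toward the shock. As long as $Z\le2/\delta$, the accumulated error is $O(\epsilon^{-5/4})$, so this bound on $Z$ persists. We obtain
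$$k\log(1/v)\big|_S=Z\big|_{y=\epsilon^2}+O(\epsilon^{-5/4}),$$
and the right side is at most $C/\delta$.

For $\theta=1$, the derivative form of (4.10) gives
$$v=2(\delta+3\epsilon^4m\cdot\omega)\,y\,\big(1+O(\epsilon^{13/8})\big)\qquad\text{at }y=\epsilon^2 .$$
Since $\rho_S-1=(1+o(1))v$ on $S$, formula (1.1) follows. The same estimate gives $\nabla w=\epsilon\nabla U(x/\epsilon)+O(\epsilon^3)$. Finally, differentiate $w=0$ twice along $S$ and use (4.3), (4.4). This shows $\|s-1\|_{C^2}=o(1)$, so $S$ is strictly convex. ∎

### 4.7 Existence

Fix a small $\epsilon$, and consider the set of $\theta\in[0,1]$ for which $(P_\theta)$ has a controlled solution. It contains $0$. It is open by Propositions 4.5 and 4.6 and the implicit function theorem.

It is also closed. Indeed, Proposition 4.6 bounds $v$ and $d$ from below in the layer, independently of $\theta$. Section 4.4 then bounds $w$ and $S$ in every $C^j$, and all conditions pass to the limit.

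At $\theta=1$ we obtain a regular flow with the properties stated in Theorem 1.

### 4.8 Uniqueness

Let $w$ be the flow just constructed. Let $\tilde w$ be any regular flow driven by $\epsilon K$, with shock $\tilde S$.

We use one observation repeatedly. If a smooth function $f$ touches $\tilde w$ at an interior point, then $A[f]=A[\tilde w]>0$ there. So $\mathcal N[f]\ge0$ at a contact from above, and $\mathcal N[f]\le0$ at a contact from below. No derivative estimates for $\tilde w$ are needed.

**Rough bounds.** By Lemma 2.3 and (2.8), Proposition 3.2 applies with a spherical flow whose parameter is $C\delta$. Thus $\tilde S$ is exponentially close to $r=1$, and
$$\tilde w\le C\delta\max(y,\epsilon^{15})^2/\ell .\tag{4.11}$$

For a lower bound let $\Theta=\int_{1/2}^{\Psi}(2T/k)^{-1/2}d\Psi$, computed from $\tilde w$. Then
$$\sqrt{2T/k}=1+\tfrac{\gamma-1}k\Theta,\qquad\Psi=\tfrac12+\Theta+\tfrac{\gamma-1}{2k}\Theta^2 .$$
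By (2.3), $|\nabla\Theta|<1$. On $\tilde S$ we have $\Psi=r^2/2$, which gives $\Theta\ge r-1$. Integrating along rays, we find $\Theta\ge-y$ and hence
$$\tilde w\ge-y^2/2\qquad(r\ge R_0\epsilon).\tag{4.12}$$
Since the exterior of $K$ is connected, $\Theta\ge-1-C\epsilon$ everywhere. By (2.3) the sound speed of $\tilde w$ is therefore at least $1/C$.

Now let $f=\epsilon^{15/8}\ell^{1/8}-C_2\epsilon^2H(x/\epsilon)$, with $C_2$ so large that $\partial_\nu f>-x\cdot\nu$ on $\Gamma$. Then $\tilde w-f$ has no minimum on $\Gamma$. At an interior minimum we would have $|z|\le C\ell$. The matrix $A[\tilde w]$ has two eigenvalues $c^2$ and one in $(0,c^2]$, so
$$0\ge A[\tilde w]:\nabla^2f\ge\tfrac1{64}c^2(\epsilon/\ell)^{15/8}-C\epsilon^3/\ell>0 .$$
The minimum is therefore on $\tilde S$, and $\tilde w\ge-C\epsilon^{15/8}$. Combined with (4.12), this gives
$$\tilde w\ge-\beta_0u^q\quad\text{for }r<1,\qquad\text{with }\beta_0=o(1).\tag{4.13}$$

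**Acoustic region.** Let $\tau_0=C_3\epsilon^{23/8}$ and $\tau_1=C_3\epsilon^{39/8}$, with $C_3$ large. We claim that
$$|\tilde w-w|\le\tau_1B\qquad(y\ge\epsilon^{15}).\tag{4.14}$$
We estimate barriers with (4.8), (4.9) and the identity
$$\mathcal N[w\pm g]=\pm A[w\pm g]:\nabla^2g+(A[w\pm g]-A[w]):\nabla^2w .$$

For the upper bound take $g=\tau B$ on $y\ge\epsilon^{15}$, with $\tau_1\le\tau\le\tau_0$. Here $A[w+g]-A_0=o(y)$, so
$$\mathcal N[w+g]=\tau\big(A_0:\nabla^2B+o(\mu)\big)<0 .$$
By (4.11), $\tilde w<w+g$ everywhere when $\tau=\tau_0$, and on $y=\epsilon^{15}$ for all these $\tau$. Contact on $\Gamma$ is excluded by $\partial_\nu g<0$. So $\tau$ can be lowered to $\tau_1$.

For the lower bound take $g=\tau B+\beta u^q$ on $y\ge\epsilon^{40}$. By (4.13), $\tilde w>w-g$ for $(\tau,\beta)=(\tau_0,\beta_0)$. We first lower $\beta$ to $0$, and then $\tau$ to $\tau_1$. Along this path $\partial_\nu g<0$ on $\Gamma$, and (4.12) excludes contact on $y=\epsilon^{40}$.

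It remains to show $\mathcal N[w-g]>0$. Put $\mu'=\tau\mu+\beta y^{7/8}$. Then $A_0:\nabla^2g\le-\mu'/C$, and the last term of the identity is $o(\mu')$ along the path. There are two cases.

- For $r\le\frac34$ we have $A[w-g]=A_0+o(1)$ and $|\nabla^2g|\le C\mu'$.
- For $r\ge\frac34$ the function $g$ is a positive multiple of $u^q$, so $g_r<0<g_{rr}$. Subtracting $g$ increases the radial component of $z$ and decreases $h$. Hence $A[w-g]_{rr}\le A[w]_{rr}=(1+o(1))u$, while the tangential block is $I+o(1)$.

In both cases $A[w-g]:\nabla^2g\le A_0:\nabla^2g+o(\mu')$. This proves (4.14).

Let $N_1$ and $N_2$ be the maxima of $|\tilde w-w|$ on $y=\epsilon^2/2$ and on $y=\epsilon^2/16$. For $y\ge\epsilon^2/16$ we have $\delta\ell^{-3}=o(\mu)$. So the computation for the upper bound also applies there to $\pm\tau(1+B)$, for $0<\tau\le\tau_1$. Lowering $\tau$ to $N_2$ gives
$$|\tilde w-w|\le N_2(1+B)\quad(y\ge\epsilon^2/16),\qquad\text{hence}\qquad N_1\le(1+o(1))N_2 .\tag{4.15}$$

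**Layer.** We now work in $y\le\epsilon^2/2$ and extend both flows by zero. By (4.7), (4.11), (4.12) and (4.14), both equal $\delta y_+^2+o(\delta\epsilon^4)$. In particular $\tilde w>0$ on $y=\epsilon^2/2$, so the maximum principle gives $\tilde w>0$ between that sphere and $\tilde S$. For $\lambda=1+\epsilon^2/4$ it follows that
$$w(\lambda x)\le\tilde w(x)\le w(x/\lambda),\tag{4.16}$$
with strictly nested shocks, and with each inequality strict wherever its right side is positive.

Decrease $\lambda$, keeping $\lambda>1$. Lemma 4.4 excludes a first contact in the interior. If $\tilde S$ touches $\lambda S$, the gradients there have lengths $G(\sigma)$ and $G(\sigma/\lambda)/\lambda<G(\sigma)$, which contradicts the ordering. Contact with $\lambda^{-1}S$ is excluded in the same way.

By (4.7) there is no contact on $y=\epsilon^2/2$ while $\lambda-1>3N_1/(\delta\epsilon^2)$. So (4.16) holds for $\lambda-1=3N_1/(\delta\epsilon^2)$, which is $o(\epsilon^2)$. Evaluate it at $y=\epsilon^2/16$, where $v=(\frac18+o(1))\delta\epsilon^2$:
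$$N_2\le(\tfrac38+o(1))N_1 .$$
With (4.15) this forces $N_1=N_2=0$. Then (4.15) and (4.16) give $\tilde w=w$. The proof of Theorem 1 is complete. ∎

### 4.9 Large piston speeds

*Proof of Theorem 2.* By uniqueness and nondegeneracy, the flows of Theorem 1 depend smoothly on $\epsilon$. Let $(0,\epsilon_*)$ be the maximal interval to which this family of regular flows extends. Proposition 3.4 gives local uniqueness along it.

Suppose that $\epsilon_*<\infty$ and that the last assertion fails. By Proposition 3.1 there is a sequence $\epsilon_j\uparrow\epsilon_*$ along which $L\le L_0<1$ on $\overline\Omega$. We derive bounds independent of $j$.

**Size and density.** Proposition 3.2, (2.8) and Lemma 2.3 give $0\le w\le C$, and $1<\sigma_1\le r\le C$ on $S$. By (2.3), $\nabla w$ is bounded and $\rho\asymp1$. So (2.1) is uniformly elliptic.

**Shock strength.** On $S$, the inequality $L<1$ reads $r^2<c^2+\sigma^2(1-\rho^{-2})$. The right side tends to $1$ as $\sigma\downarrow1$. Hence $\sigma\ge1+1/C$.

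**Distance to the piston.** Let $D$ be the distance to $\Gamma$. Extend $a=x\cdot\nu\ge1/C$ from $\Gamma$, constant along normals. Fix $\kappa>0$ with $3\kappa<1/\sup\rho$. Define $\varphi$ by $\varphi(1)=0$ and $\varphi'(t)=-(1-\kappa-\kappa t)$. Put
$$g_\lambda=\lambda a\,\varphi(D/\lambda)\qquad\text{on }\{D\le\lambda\}.$$
For very small $\lambda$, the shock lies in $\{D>\lambda\}$ and $w>g_\lambda$. Increase $\lambda$. No first contact can occur while $\lambda\le1/C$:

- On $\Gamma$ we have $\partial_\nu(w-g_\lambda)=-\kappa a<0$.
- In the interior $A[w]:\nabla^2g_\lambda\ge(C\lambda)^{-1}-C>0$.
- Contact at $D=\lambda$ would occur on $S$, with $\sigma=a+\lambda$. It would require $(a+\lambda)(1-1/\rho)=|\nabla w|\ge(1-2\kappa)a$, which is false for small $\lambda$.

So $\operatorname{dist}(S,\Gamma)\ge1/C$.

By Proposition 5.1, a subsequence converges smoothly to a regular flow driven by $\epsilon_*K$. This flow is nondegenerate by Proposition 3.4. The implicit function theorem yields a curve of solutions through it, and by local uniqueness the curve extends our family beyond $\epsilon_*$. This contradicts maximality. ∎

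## 5 Appendix

### 5.1 Regularity at the free boundary

**Proposition 5.1.** *Consider regular flows driven by $\epsilon K$, with $\epsilon$ in a compact subset of $(0,\infty)$. Suppose that $r$, $w$ and $\nabla w$ are uniformly bounded. Suppose also that $\rho$, $1-L$, $\sigma-1$ and $\operatorname{dist}(S,\Gamma)$ have uniform positive lower bounds. Then $w$ and $S$ are uniformly bounded in every $C^j$.*

*Proof.* Since $x\cdot n>1$, the shocks are uniformly Lipschitz. Near $x_0\in S$ choose the $x_3$-axis in the direction $-x_0$. Then $w_3\ge\kappa$ on $S$ near $x_0$, for a uniform $\kappa>0$.

Differentiating $\operatorname{div}(\rho z)=3\rho$ shows that $w_3$ solves a uniformly elliptic equation in divergence form, with bounded coefficients and data. The function $(\kappa-w_3)_+$ vanishes on $S$, and the exterior of $\Omega$ has uniformly positive density there. The boundary weak Harnack inequality [7, Theorem 8.26] gives Hölder decay of this function. So $w_3\ge\kappa/2$ in a neighborhood of $x_0$ of uniform size.

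There we take $(x_1,x_2,w)$ as coordinates and $x_3$ as the unknown. The conservation law $\operatorname{div}(\rho z-x)=3(\rho-1)$ has zero flux through $S$. It becomes a uniformly elliptic quasilinear equation in divergence form, with a conormal condition on the plane $w=0$. The gradient of the unknown is bounded. After flattening $\Gamma$, the problem near the piston is of the same type.

For such a problem, tangential derivatives solve linear conormal problems with bounded coefficients. The De Giorgi–Nash and Caccioppoli estimates give them a Hölder bound, and give their gradients a Morrey bound. The equation transfers the Morrey bound to the remaining second derivative. So the full gradient is uniformly Hölder continuous. The interior estimate is the same, and Schauder theory gives all higher bounds. ∎
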